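# Saturated lattice sphere packings exist in every high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A packing of equal balls is saturated if there is no room for another ball. It has been an open question whether saturated lattice packings exist in high dimensions, and the expected answer was no. We show that they exist in every sufficiently large dimension $n$. We construct a single lattice with packing density at least $n^2(\log n)^{-C}2^{-n}$ and covering density at most $(\frac12+o(1))n\log n$. The same covering bound holds for a Haar-random lattice. The proof uses a softened version of Klartag's stochastically evolving ellipsoid.

## 1. Introduction

For a lattice $\Lambda\subset\mathbb R^n$, let $\lambda_1(\Lambda)$ be its minimum distance and $\mu(\Lambda)$ its covering radius. Write $\kappa_n$ for the volume of the unit ball. The packing and covering densities are
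$$\Delta(\Lambda)=\frac{\kappa_n(\lambda_1/2)^n}{\operatorname{covol}\Lambda},\qquad \Theta(\Lambda)=\frac{\kappa_n\mu^n}{\operatorname{covol}\Lambda}.$$
The lattice packing–covering constant is
$$\gamma_n=\min_\Lambda\frac{2\mu(\Lambda)}{\lambda_1(\Lambda)}=\min_\Lambda\Big(\frac{\Theta(\Lambda)}{\Delta(\Lambda)}\Big)^{1/n}.$$
A saturated lattice packing exists in $\mathbb R^n$ exactly when $\gamma_n<2$.

### Previous results

Rogers [R1] proved $\gamma_n\le3$ in 1950, and Butler [Bu] proved $\gamma_n\le2+o(1)$ in 1972. The covering theorem of Ordentlich, Regev and Weiss [ORW1] also gives $\gamma_n\le 2+O(\frac{\log n}{n})$. None of these bounds goes below $2$.

The value $2$ matters because $\gamma_n\ge2$ would imply that the densest packings in $\mathbb R^n$ are not lattice packings. Schürmann and Vallentin [SV, §4] ask whether $\gamma_n\ge2$ ever occurs. Cohn [Co, §2.2] writes that "it is not even known whether there exist saturated lattice packings in high dimensions", and calls their existence "highly unlikely".

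For packing alone, Klartag [Kl] obtained $\Delta\ge cn^22^{-n}$. Gargava, Gröbner and Simkin [GGS] gained a further factor $\log\log n$.

For covering alone, Rogers' bound $n(\log n)^{O(1)}$ [R3] was improved in [GLPS] and [LL], and then to $Cn\log n$ in [OAI]. The last two results hold for all convex bodies. Dumer [Du] obtained $(\frac12+o(1))n\log n$ for coverings by balls without the lattice requirement. For Haar-random lattices, the best earlier bound I know is $O(n^2)$ [ORW1].

### New results

**Theorem 1.** There is a universal constant $C$ such that, for every sufficiently large $n$, some lattice $\Lambda\subset\mathbb R^n$ satisfies both
$$\Delta(\Lambda)\ge\frac{n^2}{(\log n)^C}\,2^{-n}\qquad\text{and}\qquad\Theta(\Lambda)\le\Big(\frac12+o(1)\Big)n\log n.$$

Taking the $n$-th root of the ratio gives the following.

**Corollary 2.** There is a universal constant $C'$ such that, for every sufficiently large $n$,
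$$\gamma_n\le2-\frac{2\log n-C'\log\log n}{n}<2.$$
In particular, $\mathbb R^n$ has a saturated lattice sphere packing.

**Theorem 3.** For every $\varepsilon>0$, a Haar-random lattice in $\mathbb R^n$ has covering density at most $(\frac12+\varepsilon)n\log n$ with probability tending to $1$.

Thus $\gamma_n\ge2$ can hold in only finitely many dimensions. The proof is asymptotic and does not decide those dimensions. The covering bound shows that lattices attain Dumer's density. The packing bound by itself is not a record.

### Method

Klartag lets a quadratic form perform Brownian motion and freezes its value at each lattice vector that becomes too short. The resulting lattices are atypical, so covering theorems for random lattices do not apply to them.

We show that the same Brownian motion can also fill all the holes. The lattice points near a point $y$ impose nearly orthogonal linear conditions on the form. These conditions are also nearly orthogonal to those that protect the packing. Consequently, a hole at $y$ of normalized volume $\theta\asymp n\log n$ has probability at most about $e^{-\theta}$, as for a Poisson process.

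To make this estimate possible, we slow the contact points down rather than freeze them. The covariance we use resembles that of the Dikin walk [KN]. The supermartingale in §5 is in the spirit of stochastic proofs of the Brascamp–Lieb inequality [Le]. The final passage from an almost-covering to a covering goes back to Rogers, and doing it at scale $n^{-1/2}$ is in the spirit of [Du].

## 2. Notation and two quoted theorems

Throughout, $n$ is sufficiently large and $\ell=\log n$. "Whp" means with probability tending to $1$. Error terms are uniform in the lattices and points under consideration. For matrices, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ are the Hilbert–Schmidt product and norm, and $\|\cdot\|$ is the operator norm.

Let $L$ be a Haar-random lattice of covolume $\kappa_n$, and let $\nu$ be the uniform probability measure on $\mathbb R^n/L$. A ball of radius $t<\lambda_1(L)/2$ has $\nu$-measure $t^n$. Put
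$$R=n^{1000/n},\qquad U_y=\{u\in L+y:|u|\le R\},\qquad \mathcal X=U_0\setminus\{0\}.$$

Let $\mathcal H$ be the space of traceless symmetric $n\times n$ matrices. For $u\neq0$ put
$$s(u)=n\log|u|,\qquad \hat u=u/|u|,\qquad v_u=\hat u\hat u^{\mathsf T}-I/n\in\mathcal H.$$
Then $\langle v_u,v_w\rangle=(\hat u\cdot\hat w)^2-1/n$. For a finite set $S$ of nonzero vectors, define the sum over ordered pairs
$$\Gamma(S)=\sum_{u,w\in S,\ u\ne w}\langle v_u,v_w\rangle.$$

**Mean value formula** ([Si], [R2], [Sch]). For $1\le k<n$ and Borel $f\ge0$ on $(\mathbb R^n)^k$,
$$\mathbb E\sum_{\substack{x_1,\dots,x_k\in L\\ \text{linearly independent}}}f(x_1,\dots,x_k)=\kappa_n^{-k}\int f.\tag{1}$$
In particular, the numbers $s(x)$, for $x\in L\setminus\{0\}$, have intensity $e^\sigma d\sigma$.

**Smooth covering theorem** ([ORW2, Theorem 1.3], for balls). Let $n>25$ and $\eta,\eta'\in(0,1)$. With probability at least $1-\eta'$, every ball whose radius $t$ satisfies $t^n\ge2^{112}(\eta^2\eta')^{-6.5}n^3$ contains between $(1-\eta)t^n$ and $(1+\eta)t^n$ points of $L$.

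Taking $\eta=\eta'=1/\ell$, we see that whp
$$\Big|\#\{u\in L+y:|u|\le e^{\sigma/n}\}-e^\sigma\Big|\le e^\sigma/\ell\qquad\text{for all }y\text{ and all }\sigma\ge4\ell.\tag{2}$$
In particular, $|U_y|\le2n^{1000}$.

## 3. The lattice points near a given point

Formula (1) sees only linearly independent tuples. The first two lemmas let us handle dependent ones.

**Lemma 4.** Whp, for every $k\le n/2$, any $k$ linearly independent vectors of $L$ of length at most $3$ span a parallelepiped of volume at least $\exp(-6k^2\ell/n)$. In particular, $\lambda_1(L)\ge0.9$.

*Proof.* The bounds $\kappa_j\le2^j$ and $\kappa_i\ge2\kappa_{i-1}/i$ give $\kappa_j\kappa_{n-j}/\kappa_n\le n^j$. So for a subspace $E$ of dimension $j<k$,
$$\frac1{\kappa_n}\int_{|w|\le3}\operatorname{dist}(w,E)^{-(n-k)}dw\le\frac{3^j\kappa_j\,n\kappa_{n-j}}{\kappa_n}\int_0^3t^{k-j-1}dt\le n^{2k}.$$
The volume of a parallelepiped is the product of the distances from each vector to the span of its predecessors. By (1), the expected number of $k$-tuples with volume less than $\tau$ is therefore at most $\tau^{n-k}n^{2k^2}$. For $\tau=\exp(-6k^2\ell/n)$ this is at most $n^{-k^2}$. Sum over $k$. ∎

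**Lemma 5.** There is a universal constant $C_0\ge20$ such that the following holds with $H=\ell^{C_0}$. Suppose that $L$ satisfies Lemma 4. Then for every $y$, every integer $1\le r\le n/\ell^2$, and every subspace $E$ of dimension at most $r$,
$$\#\{u\in U_y:|P_Eu|\ge1/20\}\le Hr,$$
where $P_E$ is the orthogonal projection onto $E$.

*Proof.* Put $\rho=1/20$. Let $S$ be the set being counted, which we may assume is nonempty. Let $N(k)$ be the largest number of points of $U_y$ in a $k$-dimensional subspace. We first show that, for universal constants $r_0$ and $C$,
$$|S|\le C\,\frac rk\,N(k)\qquad\text{if }r\ge r_0\text{ and }k=\lfloor r^{2/3}\rfloor.\tag{3}$$

Sample $u_1,\dots,u_k$ independently and uniformly from $S$, and put $w_i=(u_i,k^{-1/2})\in\mathbb R^{n+1}$. Let $d_i$ be the distance from $w_i$ to the span of its predecessors.

The $u_i$ with $d_i>0$ are affinely independent. Their differences from $u_1$ lie in $L$ and have length at most $3$. Also, $w_1$ is at distance at least $k^{-1/2}$ from the span of these differences. Lemma 4 therefore gives
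$$\prod_{d_i>0}d_i\ge k^{-1/2}e^{-6k^2\ell/n}.$$
Since $\log t\le t-1$ and $\mathbb P(d_i=0)\le N(k)/|S|$, it follows that
$$-\log k-\frac{12k^2\ell}n\le\sum_{i=1}^k(\mathbb Ed_i^2-1)+\frac{kN(k)}{|S|}.\tag{4}$$

We next bound $\mathbb Ed_{j+1}^2$ for $0\le j<k$. Write $w=w_{j+1}$ and set
$$J=\mathbb E\,ww^{\mathsf T},\qquad B=(3I+jJ)^{-1},\qquad z=\sum_{i\le j}(Bw\cdot w_i)w_i.$$
Then $\mathbb E(w\cdot z)=j\operatorname{Tr}(BJ^2)$. Since $|w_i|^2\le3$,
$$\mathbb E|z|^2\le3j\operatorname{Tr}(B^2J^2)+j^2\operatorname{Tr}(B^2J^3)=j\operatorname{Tr}(BJ^2).$$
The $r$ largest eigenvalues $\alpha_1,\dots,\alpha_r$ of $J$ have sum $\sigma\in[\rho^2,3]$, because $\mathbb E|P_Eu_1|^2\ge\rho^2$. By Cauchy–Schwarz,
$$\operatorname{Tr}(BJ^2)\ge\sum_{i\le r}\frac{\alpha_i^2}{3+j\alpha_i}\ge\frac{\sigma^2}{3r+j\sigma}\ge\frac{\rho^4}{6r}.$$
Hence
$$\mathbb Ed_{j+1}^2\le\mathbb E|w-z|^2\le R^2+\frac1k-\frac{\rho^4j}{6r}.$$

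Insert this in (4) and use $R^2=1+O(\ell/n)$:
$$\frac{\rho^4k(k-1)}{12r}\le\log k+1+O\Big(\frac{k^2\ell}n\Big)+\frac{kN(k)}{|S|}.$$
For $r_0\le r\le n/\ell^2$, the first three terms on the right total at most half of the left side. This proves (3).

The points of $U_y$ are $0.9$-separated, so at most one has length less than $\rho$. Thus (3) implies $N(r)/r\le(C+1)N(k)/k$. For $r<r_0$, comparing volumes gives $N(r)\le4^{r_0}$. Iterating $O(\log\ell)$ times gives $N(r)\le\ell^{O(1)}r$. Now apply (3) once more, with $\max(r,r_0)$ in place of $r$. ∎

Fix the parameters
$$\delta=\frac{H^4}{\sqrt n},\qquad q=\Big\lfloor\frac n{H^7}\Big\rfloor,\qquad m=\lfloor n^{3/4}\rfloor,\qquad M=\frac{n^2}{H^{17}}.$$
Call two nonzero vectors $u,w$ *linked* if $|\hat u\cdot\hat w|>\delta$. Call $y$ *regular* if every linearly independent sequence $w_1,\dots,w_k$ in $\mathcal X\cup U_y$ with $k\le n/2$ has the following properties.

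- **(R1)** $\sum_i(\hat w_i\cdot e)^2\le\ell^2$ for every unit vector $e$.
- **(R2)** If $k=2q$, then some pair $w_{2i-1},w_{2i}$ is not linked.
- **(R3)** If $k\le m$ and no two of the $w_i$ are linked, then $\Gamma(\{w_1,\dots,w_k\})\le n^{0.4}/2$.

**Lemma 6.** Whp, the irregular points have $\nu$-measure at most $n^{-n}$.

*Proof.* First consider independent uniform unit vectors $\omega_1,\dots,\omega_k$, where $k\le n/2$. Condition a standard Gaussian vector on its direction and apply Jensen's inequality. For symmetric $Q$ with $\|Q\|\le n/4$, this gives
$$\mathbb Ee^{\omega\cdot Q\omega}\le\det(I-2Q/n)^{-1/2}.$$
In particular, for a unit vector $e$, and for $Q\in\mathcal H$ with $\|Q\|\le n/4$,
$$\mathbb E\exp\big(n(\omega\cdot e)^2/4\big)\le\sqrt2,\qquad \mathbb E\exp(\omega\cdot Q\omega)\le\exp(2|Q|^2/n^2).\tag{5}$$

By (5) and a $1/4$-net of the sphere of size at most $9^n$, property (R1) fails with probability at most $9^n2^{k/2}e^{-n\ell^2/8}$. Property (R2) fails with probability at most $(\sqrt2e^{-H^8/4})^q\le e^{-nH/5}$.

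For (R3), put $Q_j=\sum_{i\le j}v_{\omega_i}$, so that $\Gamma=2\sum_j\omega_j\cdot Q_{j-1}\omega_j$. Suppose that $j\le m$ and no two of $\omega_1,\dots,\omega_j$ are linked. Their Gram matrix is then within Hilbert–Schmidt distance $m\delta$ of the identity, and
$$|Q_j|^2\le m+m^2\delta^2\le2m,\qquad\|Q_j\|\le1+m\delta.$$
Take $\lambda=n^{0.7}$, so that $\lambda(1+m\delta)\le n/4$. Applying (5) successively gives
$$\mathbb E\big[e^{\lambda\Gamma/2};\ \text{no linked pair}\big]\le e^{4\lambda^2m^2/n^2}\le e^{4n^{0.9}}.$$
So (R3) fails with probability at most $\exp(4n^{0.9}-n^{1.1}/4)$. The three failure probabilities total at most $e^{-n\ell^2/9}$.

Now let $L$ be random and $y\sim\nu$. Specify which of the $w_i$ are to lie in $L$ and which in $L+y$. The expected sum of any $f\ge0$ over such linearly independent tuples is at most $\kappa_n^{-k}\int f$. If all the $w_i$ lie in $L$, this is (1). Otherwise, choose one $w_{i_0}\in L+y$ and subtract it from the other members of $L+y$ in the tuple. This leaves $k-1$ independent vectors of $L$. Averaging over $y$ turns the sum over $w_{i_0}$ into $\kappa_n^{-1}\int dw_{i_0}$, and (1) applies to the rest.

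Consequently
$$\mathbb E\,\nu(\text{irregular})\le\sum_{k\le n/2}(2n^{1000})^ke^{-n\ell^2/9}\le e^{-n\ell^2/10}.$$
Markov's inequality finishes the proof. ∎

Call a set $V\subset U_y\setminus\{0\}$ *admissible* if it has the following two properties.

- **(A1)** $\Gamma(S)\le n^{0.4}$ for every $S\subset V$ with $|S|\le m$.
- **(A2)** $\sum_{x\in\mathcal C}\langle v_x,v_u\rangle^2\le2\ell^{-16}$ for every $u\in V$ and every $\mathcal C\subset\mathcal X$ with $|\mathcal C|\le M$.

**Lemma 7.** Suppose that $L$ satisfies Lemma 4, that $y$ is regular, and that $\operatorname{dist}(y,L)\ge0.9$.

(a) For every unit vector $e$ and every $t\in[\delta,1]$, at most $H^2/t^2$ points $u\in U_y$ satisfy $|\hat u\cdot e|\ge t$.

(b) Give the points of $U_y$ weights in $[0,1]$, with total weight $\Phi$. Then some admissible set has weight at least $\Phi/2-n$. If $\operatorname{dist}(2y,L)\ge3\delta$, some admissible set has weight at least $\Phi-n$.

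*Proof.* All vectors of $\mathcal X\cup U_y$ have length in $[0.9,R]$.

(a) By (R1), the points in question span a subspace of dimension at most $\ell^2/t^2\le n/\ell^2$. By Lemma 5, there are at most $H\ell^2/t^2$ of them.

(b) Take a maximal family of linked pairs in $\mathcal X\cup U_y$ whose members are jointly linearly independent. By (R2), their span $E$ has dimension less than $2q$. Put
$$\mathcal N=\{w\in\mathcal X\cup U_y:|P_Ew|\ge1/20\}.$$
Lemma 5, applied to $U_0$ and $U_y$, gives $|\mathcal N|\le4qH\le4n/H^6$. We claim that
$$w,w'\in(\mathcal X\cup U_y)\setminus\mathcal N,\quad\min_\pm|w\pm w'|\ge0.4\quad\Longrightarrow\quad w,w'\text{ are not linked}.\tag{6}$$
If they were linked, maximality would make their projections onto $E^\perp$ parallel. These projections have lengths in $[0.85,R]$. For one choice of sign we would get $|w\pm w'|\le R-0.85+0.1<0.4$, a contradiction.

We now delete points from $U_y$ in three steps.

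*Step 1.* Delete the points of $\mathcal N$. For $u\in U_y$ and $x\in\mathcal X$, the vectors $u\pm x$ lie in $L+y$, so they have length at least $0.9$. By (6), any $x\in\mathcal X$ linked to a remaining $u$ belongs to $\mathcal N$.

*Step 2.* Delete every remaining $u$ for which
$$\sum_{x\in\mathcal X\text{ linked to }u}(\hat x\cdot\hat u)^4>\ell^{-16}.$$
To count these points, fix $x$ and list the values $|\hat x\cdot\hat u|>\delta$ as $t_1\ge t_2\ge\cdots$. Part (a) gives $t_j^2\le H^2/j$, so $\sum_jt_j^4\le2H^4$. Hence this step deletes at most $2H^4\ell^{16}|\mathcal N|=o(n)$ points.

For a linked pair, $\langle v_x,v_u\rangle^2\le(\hat x\cdot\hat u)^4$. For an unlinked pair, $|\langle v_x,v_u\rangle|\le\delta^2$. Since $M\delta^4=1/H\le\ell^{-16}$, the remaining points satisfy (A2).

*Step 3.* Call $u,u'\in U_y$ *opposite* if $|u+u'|<0.4$. The coset $L+2y$ contains at most one vector $z$ of length less than $0.4$. So all opposite pairs have the same sum $z$, and these pairs are disjoint. Delete the lighter member of each remaining opposite pair. This loses at most half of the weight.

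If $\operatorname{dist}(2y,L)\ge3\delta$, then one member $u$ of each opposite pair satisfies $\hat u\cdot\hat z\ge|z|/(2R)\ge\delta$. By (a), there are then at most $n/H^6$ such pairs.

The remaining set $V$ therefore has the asserted weight. By (6), it contains no linked pair.

To check (A1), let $S\subset V$ with $|S|\le m$, and let $G$ be the Gram matrix of the vectors $\hat u$, $u\in S$. Then $\dim\ker G\le|G-I|^2\le m^2\delta^2$. So removing at most $m^2\delta^2$ points makes $S$ linearly independent. Each removal changes $\Gamma$ by at most $2m\delta^2$. By (R3),
$$\Gamma(S)\le\tfrac12n^{0.4}+2m^3\delta^4\le\tfrac12n^{0.4}+2H^{16}n^{1/4}\le n^{0.4}.\qquad∎$$

## 4. The evolving ellipsoid

Put $T=10\ell$ and define $b$ by
$$e^{b+T/2}=M/\ell,$$
so that $b=(-3+o(1))\ell$. We take $\beta=\ell^3$ for Theorem 1 and $\beta=0$ for Theorem 3.

Let $W_t$ be a standard Brownian motion in $\mathcal H$, independent of $L$. Define $X_0=0$ and
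$$dX_t=\Sigma_t^{1/2}dW_t,\qquad \Sigma_t=\Big(\mathrm{Id}_{\mathcal H}+\beta\sum_{x\in\mathcal C_t}v_x\otimes v_x\Big)^{-1},$$
where
$$s_u(t)=s(u)+\langle X_t,v_u\rangle,\qquad\mathcal C_t=\Big\{x\in\mathcal X:\min_{t'\le t}s_x(t')\le b\Big\}.$$
The contact set $\mathcal C_t$ increases inside the finite set $\mathcal X$, and $\Sigma_t$ is constant between successive hitting times. The process is therefore defined by finitely many successive Brownian pieces.

We have $0\le\Sigma_t\le\mathrm{Id}$, and
$$\langle\Sigma_tv_u,v_u\rangle\ge1-\frac1n-\beta\sum_{x\in\mathcal C_t}\langle v_x,v_u\rangle^2.\tag{7}$$
If $\beta>0$ and $x\in\mathcal C_t$, then $\Sigma_t\le(\mathrm{Id}+\beta v_x\otimes v_x)^{-1}$, so
$$\langle\Sigma_tv_x,v_x\rangle\le1/\beta.\tag{8}$$

Set $A=I+2X_T/n$ and $|u|_A^2=u\cdot Au$. Our lattice will be $\Lambda=A^{1/2}L$. Write $\xi_u=\langle X_T,v_u\rangle$, so that $|u|_A^2=|u|^2(1+2\xi_u/n)$. Whenever $\|A-I\|\le1/2$, this gives
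$$s_u(T)-2\xi_u^2/n\le n\log|u|_A\le s_u(T).\tag{9}$$

The next proposition follows Klartag's argument.

**Proposition 8.** Whp over $L$ and $W$:

1. $|\mathcal C_T|\le M$.
2. $\|A-I\|=O(\sqrt{\ell/n})$ and $\log\det A=-T+o(1)$.
3. If $\beta=\ell^3$, then $|x|_A^n\ge e^{b-2}$ for every $x\in L\setminus\{0\}$.

*Proof.* We use the standard bound
$$\mathbb P\Big(\sup_{t\le T}Y_t\ge h\Big)\le e^{-h^2/(2v)}\tag{10}$$
for a continuous martingale with $Y_0=0$ and $[Y]_T\le v$. Given $L$, it applies to $\pm\langle X_t,v_u\rangle$ with $v=T$.

*Part 1.* By (1) and (10),
$$\mathbb E|\mathcal C_T|\le e^b+\int_b^\infty e^{\sigma-(\sigma-b)^2/(2T)}d\sigma\le(1+\sqrt{2\pi T})e^{b+T/2}=o(M).$$

*Part 2.* Applying (10) on a $1/4$-net of the sphere gives $\|X_T\|\le6\sqrt{nT}$ whp. By Itô's formula,
$$|X_T|^2=\int_0^T\operatorname{Tr}\Sigma_t\,dt+2\int_0^T\langle X_t,dX_t\rangle.$$
Since $\mathbb E|X_t|^2\le n^2t$, the last term has second moment at most $2n^2T^2$. On the event in part 1,
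$$\dim\mathcal H-M\le\operatorname{Tr}\Sigma_t\le\dim\mathcal H=\frac{n(n+1)}2-1.$$
As $MT=o(n^2)$, we get $2|X_T|^2/n^2=T+o(1)$ whp. Since $X_T$ is traceless,
$$\log\det A=-\frac{2|X_T|^2}{n^2}\big(1+O(\sqrt{\ell/n})\big)=-T+o(1).$$

*Part 3.* Whp $\mathcal C_0$ is empty, since its expected size is $e^b$. By (8) and (10), the probability that a given $s_x$ drops by $1$ between its contact time and $T$ is at most $e^{-\beta/(2T)}=e^{-\ell^2/20}$. Also, $\mathbb P(|\xi_x|>\ell^2\mid L)\le2e^{-\ell^3/20}$.

Since $\mathbb E|\mathcal X|=n^{1000}$, whp every $x\in\mathcal X$ has $s_x(T)\ge b-1$ and $|\xi_x|\le\ell^2$. Now (9) proves the claim for $x\in\mathcal X$.

The other nonzero $x\in L$ have $s(x)>100T$. For them, (10) gives
$$\mathbb P\big(|\xi_x|>s(x)/4\mid L\big)\le2e^{-3s(x)}.$$
By (1), whp none of these events occurs. Since $2|\xi_x|/n\le1/2$ by part 2, inequality (9) gives $n\log|x|_A\ge s(x)/2>b$. ∎

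## 5. Holes are unlikely

Fix $\varepsilon\in(0,1/4)$ and put
$$\theta=\Big(\frac12+\varepsilon\Big)n\ell,\qquad a=\log\theta-T/2.$$
With $\mathsf N$ a standard Gaussian variable, define
$$\psi(z)=\frac{1-1/\ell}{1+e^{\ell^3z}},\qquad p(t,z)=\mathbb E\,\psi\big(z-a+\sqrt{T-t}\,\mathsf N\big),\qquad g=-\log(1-p).$$
Primes denote derivatives in $z$. We have $0\le-\psi'\le\ell^3\psi$ and $|\psi''|\le\ell^6\psi$, and the same bounds hold for $p$. Moreover, $1-p\ge1/\ell$ and $\partial_tp+\frac12p''=0$. Therefore
$$p\le g\le\log\ell,\qquad0\le-g'\le\ell^4p,\qquad|g''|\le2\ell^8g,\qquad\partial_tg+\tfrac12g''=\tfrac12(g')^2.\tag{11}$$

**Lemma 9.** If $L$ satisfies (2), then for every $y\notin L$,
$$\sum_{u\in U_y}p(0,s(u))\ge(1-o(1))\theta.$$

*Proof.* Let $G$ be a centered Gaussian variable of variance $T$. Since $\psi(z)\ge1-o(1)$ for $z\le-1/\ell$, the sum is at least
$$(1-o(1))\,\mathbb E\,\#\{u\in U_y:s(u)\le a+G-1/\ell\}.$$
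We have $a+T=(6+o(1))\ell$. So when $|G-T|\le\ell$, the threshold lies in $[4\ell,1000\ell]$ and (2) applies. Finally,
$$\mathbb E\big[e^{a+G};\,|G-T|\le\ell\big]=e^{a+T/2}\,\mathbb P(|G|\le\ell)=(1-o(1))\theta.\qquad∎$$

Call $u$ *captured* if $s_u(T)\le a+1/\ell$.

**Proposition 10.** Fix $L$ satisfying (2) and a point $y$. Let $V\subset U_y$ be admissible, and suppose that $\sum_{u\in V}p(0,s(u))\ge z_0$, where $0\le z_0\le n\ell$. Then
$$\mathbb P_W\big(|\mathcal C_T|\le M\text{ and fewer than }n\text{ points of }V\text{ are captured}\big)\le e^{-z_0+O(n\log\ell)}.$$

*Proof.* Put $Z_t=\sum_{u\in V}g(t,s_u(t))$. Write $g_u'$ and $g_u''$ for the derivatives at $(t,s_u(t))$. Let $\tau$ be the first time that $|\mathcal C_t|>M$. We work at times $t<\tau\wedge T$.

*Drift.* Put $\alpha_u=\langle\Sigma_tv_u,v_u\rangle$. By (7) and (A2), $0\le1-\alpha_u\le\ell^{-12}$ for $u\in V$. By Itô's formula and (11), the drift of $Z$ is
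$$\frac12\sum_u(g_u')^2-\frac12\sum_u(1-\alpha_u)g_u''\ \ge\ \frac12\sum_u(g_u')^2-\ell^{-4}Z.\tag{12}$$

*Quadratic variation.* Averaging (A1) over subsets of size $m$ shows that every $S\subset V$ satisfies
$$\Gamma(S)\le n^{0.4}\Big(1+\frac{2|S|(|S|-1)}{m^2}\Big).$$
Choose $S$ by including each $u$ independently with probability $c_u=-g_u'/\ell^4$. By (11), $c_u\in[0,1]$ and $\sum_uc_u\le Z$. Taking expectations gives
$$\sum_{u\ne w}c_uc_w\langle v_u,v_w\rangle\le n^{0.4}(1+2Z^2/m^2).$$
Since $\Sigma_t\le\mathrm{Id}$, it follows that
$$\frac{d[Z]}{dt}\le\Big|\sum_ug_u'v_u\Big|^2\le\sum_u(g_u')^2+\ell^8n^{0.4}\Big(1+\frac{2Z^2}{m^2}\Big).\tag{13}$$

*A supermartingale.* Put $K=n\ell^2$ and $F(z)=(1+z/K)^{1-K}$. For $z\ge0$,
$$0\le F''\le-F'\le F,\qquad-zF'\le KF,\qquad z^2F''\le K^2F.$$
Apply Itô's formula to $F(Z_t)$ and use (12) and (13). The sum $\sum_u(g_u')^2$ has coefficient $\frac12(F'+F'')\le0$. So the drift of $F(Z_t)$ is at most
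$$\Big[\ell^{-4}K+\ell^8n^{0.4}\Big(1+\frac{K^2}{m^2}\Big)\Big]F(Z_t)=\Big[\frac n{\ell^2}+O(\ell^{12}n^{0.9})\Big]F(Z_t)\le\frac nT\,F(Z_t).$$
Thus $e^{-nt/T}F(Z_t)$, stopped at $\tau$, is a bounded supermartingale. Since $Z_0\ge z_0$ and $z_0\le n\ell$,
$$\mathbb E\big[F(Z_T);\,|\mathcal C_T|\le M\big]\le e^nF(z_0)\le e^{2n-z_0}.$$

Suppose that fewer than $n$ points of $V$ are captured. Each captured point contributes at most $\log\ell$ to $Z_T$. Each other point contributes at most $2e^{-\ell^2}$, and $|V|\le2n^{1000}$. Hence $Z_T\le n\log\ell+1$, and so
$$F(Z_T)\ge e^{-Z_T}\ge e^{-n\log\ell-1}.$$
Markov's inequality finishes the proof. ∎

## 6. Proofs of the theorems

Until the last two paragraphs, $\beta$ may be either $0$ or $\ell^3$.

Call $y\in\mathbb R^n/L$ *good* if one of the following holds:

- $\operatorname{dist}(y,L)<0.9$;
- $\operatorname{dist}(y,L)\ge0.9$, the point $y$ is regular, and at least $n$ points of $U_y$ are captured.

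Otherwise call $y$ *bad*.

**The bad set is small.** Fix $L$ satisfying (2) and the conclusions of Lemmas 4 and 6. Let $y$ be regular with $\operatorname{dist}(y,L)\ge0.9$. Apply Lemma 7(b) with the weights $p(0,s(u))$. The admissible set it provides does not depend on $W$. By Lemma 9 and Proposition 10,
$$\mathbb P_W\big(y\text{ is bad},\ |\mathcal C_T|\le M\big)\le\begin{cases}e^{-\theta+o(n\ell)}&\text{if }\operatorname{dist}(2y,L)\ge3\delta,\\ e^{-\theta/2+o(n\ell)}&\text{otherwise.}\end{cases}$$
The map $y\mapsto2y$ preserves $\nu$. So the second case occurs on a set of measure at most $(3\delta)^n=e^{-n\ell/2+o(n\ell)}$. By Fubini's theorem,
$$\mathbb E_W\big[\nu(\text{bad});\,|\mathcal C_T|\le M\big]\le n^{-n}+e^{-\theta+o(n\ell)}+e^{-n\ell/2-\theta/2+o(n\ell)}\le e^{-(1/2+\varepsilon-o(1))n\ell}.$$
By Markov's inequality and Proposition 8, whp over $L$ and $W$,
$$\nu(\text{bad})\le e^{-(1+\varepsilon)n\ell/2}.\tag{14}$$

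**Every point is covered.** Assume (14) and parts 1 and 2 of Proposition 8. Put
$$h=\frac1{n\delta\ell}=\frac1{\sqrt n\,H^4\ell}.$$
A ball of radius $h$ has $\nu$-measure $h^n=e^{-n\ell/2-o(n\ell)}$, which exceeds (14). So every $y'\in\mathbb R^n$ can be written as $y+z$, with $y$ good and $|z|\le h$. Note also that $e^{a/n}=1-o(1)$.

If $\operatorname{dist}(y,L)<0.9$, choose $u\in L+y$ with $|u|<0.9$. Then $|u+z|_A\le0.9+o(1)<e^{a/n}$.

Otherwise $U_y$ has at least $n$ captured points. By Lemma 7(a), at most $n/H^6$ of them satisfy $|\hat u\cdot Az|>\delta|Az|$. Choose a captured point $u$ that does not. By (9),
$$|u+z|_A^2\le e^{2(a+1/\ell)/n}+4R\delta h+2h^2=e^{2a/n}\Big(1+O\Big(\frac1{n\ell}\Big)\Big).$$

In both cases $u+z\in L+y'$. Hence $\Lambda=A^{1/2}L$ satisfies $\mu(\Lambda)^n\le(1+o(1))e^a$. Its covolume is $\kappa_n\sqrt{\det A}=\kappa_ne^{-T/2+o(1)}$. We conclude that whp
$$\Theta(\Lambda)\le(1+o(1))e^{a+T/2}=\Big(\frac12+\varepsilon+o(1)\Big)n\log n.\tag{15}$$

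**Proof of Theorem 1.** Take $\beta=\ell^3$. By Proposition 8, whp
$$2^n\Delta(\Lambda)\ge e^{b-2+T/2+o(1)}\ge\frac M{8\ell}\ge\frac{n^2}{(\log n)^{18C_0}}.$$
Whp this holds together with (15). The exponent $18C_0$ does not depend on $\varepsilon$. Letting $\varepsilon\to0$ sufficiently slowly proves the theorem. ∎

**Proof of Theorem 3.** Take $\beta=0$. Then $A=I+2W_T/n$ is independent of $L$, and it is positive definite whp. Conditionally on any positive definite value of $A$, the lattice $(\det A)^{-1/(2n)}A^{1/2}L$ is Haar-distributed, by $SL_n(\mathbb R)$-invariance. Covering density is invariant under scaling, so (15) holds whp for a Haar-random lattice. Since $\varepsilon$ was arbitrary, the theorem follows. ∎

## References

- [Bu] G. J. Butler, *Simultaneous packing and covering in Euclidean space*, Proc. London Math. Soc. (3) 25 (1972).
- [Co] H. Cohn, *Order and disorder in energy minimization*, Proc. ICM 2010; arXiv:1003.3053.
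- [Du] I. Dumer, *Covering spheres with spheres*, Discrete Comput. Geom. 38 (2007).
- [GGS] N. Gargava, M. Gröbner, M. Simkin, *A cyclotomic gluing construction for lattice sphere packings*, arXiv:2610.12619.
- [GLPS] J. Gao, X. Liu, O. Pikhurko, S. Sun, *New upper bound for lattice covering by spheres*, Mathematika 72 (2026), e70066.
- [Kl] B. Klartag, *Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid*, arXiv:2504.05042.
- [KN] R. Kannan, H. Narayanan, *Random walks on polytopes and an affine interior point method for linear programming*, Math. Oper. Res. 37 (2012).
- [Le] J. Lehec, *Short probabilistic proof of the Brascamp–Lieb and Barthe theorems*, Canad. Math. Bull. 57 (2014).
- [LL] H. Li, X. Liu, *Nearly sharp bounds for lattice coverings by convex bodies*, arXiv:2607.28429.
- [OAI] OpenAI, *A single-lattice covering bound of order n log n*, preprint, September 2026, github.com/openai/math.
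- [ORW1] O. Ordentlich, O. Regev, B. Weiss, *New bounds on the density of lattice coverings*, J. Amer. Math. Soc. 35 (2022).
- [ORW2] O. Ordentlich, O. Regev, B. Weiss, *Bounds on the density of smooth lattice coverings*, arXiv:2311.04644.
- [R1] C. A. Rogers, *A note on coverings and packings*, J. London Math. Soc. 25 (1950).
- [R2] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).
- [R3] C. A. Rogers, *Lattice coverings of space*, Mathematika 6 (1959).
- [Sch] W. M. Schmidt, *Mittelwerte über Gitter*, Monatsh. Math. 61 (1957).
- [Si] C. L. Siegel, *A mean value theorem in geometry of numbers*, Ann. of Math. 46 (1945).
- [SV] A. Schürmann, F. Vallentin, *Computational approaches to lattice packing and covering problems*, Discrete Comput. Geom. 35 (2006); arXiv:math/0403272.
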